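# THE LOSS OF BOUNDARY CONDITIONS FOR THE DIFFUSIVE HAMILTON–JACOBI EQUATION AS A FREE BOUNDARY PROBLEM

Claude

*Autonomous unpublished manuscript*

**Abstract:** For $p>2$, the viscosity solution of $u_t-\Delta u=|\nabla u|^p$ with zero Dirichlet data may become positive on the boundary after gradient blowup. We develop a regularity theory for this loss of boundary conditions in every dimension, without symmetry or monotonicity assumptions.

For every solution, the boundary function $u-(p-2)^{-1}u_\nu^{2-p}$ is $C^1$ through all blowups, losses and recoveries. The trace of $u$ is $C^\infty$ where it is positive, and the free boundary enclosing this region is $C^\infty$ near its regular points. Up to the free boundary the trace is $C^{1,\gamma}$ in space, with the optimal exponent $\gamma=1/((p-1)(p-2))$ when $p>3$. For almost every multiple of a given datum there are only finitely many losses and recoveries. For an open and dense set of domains and data, the free boundary is a compact hypersurface in space-time, smooth except at finitely many points of Morse type.

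**Keywords:** Diffusive Hamilton–Jacobi equation, loss of boundary conditions, free boundary, optimal regularity, generic regularity

## 1. Introduction.

This paper is about the behavior after blowup of the solutions of
$$
\begin{cases}u_t-\Delta u=|\nabla u|^p,& x\in\Omega,\ t>0,\\ u=0,& x\in\partial\Omega,\ t>0,\\ u(x,0)=u_0(x),& x\in\Omega.\end{cases}\tag{1.1}
$$
Here $p>2$, $\Omega\subset\mathbb R^n$ is a bounded $C^\infty$ domain, $n\ge2$, and
$$u_0\in X:=\{v\in C^1(\overline\Omega);\ v\ge0,\ v\not\equiv0,\ v=0\text{ on }\partial\Omega\}.$$

The **classical solution** exists up to a time $T^*\le\infty$. For large data $T^*$ is finite, and $\nabla u$ blows up on the boundary [23]. Barles and Da Lio [3] showed that the solution continues as a unique **global viscosity solution** $u\in C(\overline\Omega\times[0,\infty))$. It solves the equation classically inside $\Omega$. For large times it is again classical up to the boundary, and it decays in $C^1(\overline\Omega)$ [21].

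In between, $u$ may take positive boundary values. This **loss of boundary conditions** was established by Porretta and Souplet [19] and by Quaas and Rodríguez [22]. It is also shown in [19] that the loss can affect the whole boundary, an almost arbitrary open part of it, or no point at all in spite of blowup. The last case is a threshold phenomenon in every dimension [9].

For $n=1$, and for radial solutions, the subsequent evolution is understood. The boundary value is $C^1$ in time during a loss [20], there are finitely many transitions [14], and their rates are classified [15]. The results on transitions rest on zero-number arguments, and the higher dimensional problem is raised as open in [20]. For $n\ge2$ it is known that arbitrarily many losses can occur [14], and that the trace is Lipschitz in time and $\frac{p-2}{p-1}$-Hölder in space [6, 19]. We know of no earlier result on the differentiability of the trace, or on the regularity of the interface between the points where the boundary condition is lost and those where it holds.

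Our purpose is to treat this interface as a **free boundary** and to prove its regularity.

## 2. Main results.

Let $\nu$ be the inner unit normal and $M=\partial\Omega\times(0,\infty)$. The gradient along $\partial\Omega$ is denoted by $\nabla_x$. We set
$$\sigma=\frac1{p-1},\qquad\beta=1-\sigma,\qquad\kappa=\frac{\sigma^2}{\beta}=\frac1{(p-1)(p-2)},\qquad\gamma=\min(\beta,\kappa),$$
and note that $\gamma\le\sigma$.

The first result says that gradient blowup and loss of boundary conditions are described by a **single $C^1$ function**, which we call the signed trace.

**Theorem 1.** *Let $u_0\in X$. The limit $u_\nu(x,t)=\lim_{s\to0}\nu\cdot\nabla u(x+s\nu,t)\in(0,\infty]$ exists at every point of $M$. The function*
$$\Phi=u-\frac1{p-2}\,u_\nu^{2-p}$$
*belongs to $C^1(M)$, and $\nabla_x\Phi,\ \Phi_t\in C^{\gamma,\gamma/2}_{loc}(M)$. Moreover $u=\Phi_+$ on $M$, the solution is classical near each point where $\Phi<0$, and, locally uniformly on $M$,*
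$$\nu\cdot\nabla u(x+s\nu,t)=\Big[(p-1)s+\big((p-2)\Phi_-(x,t)\big)^{1/\beta}\Big]^{-\sigma}+O(s^\gamma).\tag{2.1}$$

The **loss region** is thus $\mathcal L=\{\Phi>0\}$. The **free boundary** is the compact set
$$\Gamma=\{\Phi=0\}=\{(x,t)\in M;\ u=0\text{ and }u_\nu=\infty\}.$$
We put $\Gamma_0=\Gamma\cap\{\nabla_x\Phi=0\}$ and $\Sigma=\Gamma_0\cap\{\Phi_t=0\}$. The points of $\Gamma\setminus\Gamma_0$ are called regular.

**Theorem 2.** *Let $u_0\in X$.*

*(i) $\Phi$ is $C^\infty$ on $M\setminus\Gamma$. In particular, the trace of $u$ is $C^\infty$ in $\mathcal L$.*

*(ii) Near each regular point, $\Gamma$ is a $C^\infty$ hypersurface of $M$.*

Although the free boundary is smooth there, the trace is not smooth up to it. For $p>3$ the exponent of Theorem 1 is **optimal at every regular point**.

**Theorem 3.** *Let $p>3$, so that $\gamma=\kappa$, and let $(x_0,t_0)\in\Gamma\setminus\Gamma_0$. The restriction of $u(\cdot,t_0)$ to the closure of $\{x\in\partial\Omega;\ u(x,t_0)>0\}$ is not of class $C^{1,\gamma'}$ near $x_0$ for any $\gamma'>\gamma$.*

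We turn to the global structure of the loss region. We first fix the domain and vary only the **amplitude** of the datum.

**Theorem 4.** *Let $u_0\in X$. For almost every $\lambda>0$, the solution with datum $\lambda u_0$ has the following properties.*

*(i) There are finitely many times $T_1<\dots<T_{2k}$, $k\ge0$, such that the boundary condition is lost exactly during the intervals $(T_{2i-1},T_{2i})$, and $u$ is classical outside their closures. On the two sides of each $T_i$, respectively, $\max_{\partial\Omega}u$ is comparable to $|t-T_i|$ and $\max_{\partial\Omega}u_\nu$ is comparable to $|t-T_i|^{-1/(p-2)}$.*

*(ii) $\mathcal H^{n-1}(\Gamma)<\infty$ and $\mathcal H^{n-2}(\Sigma)=0$. In particular, if $n=2$, then $\Gamma$ is a finite union of disjoint closed $C^1$ curves.*

If the domain may also be perturbed, we obtain a complete picture **in every dimension**. We say that $(\Omega_i,u_{0,i})\to(\Omega,u_0)$ if there are diffeomorphisms $\Theta_i:\overline\Omega\to\overline\Omega_i$ with $\Theta_i\to\mathrm{id}$ in $C^\infty$ and $u_{0,i}\circ\Theta_i\to u_0$ in $C^1$. We shall see that the Hessian $H=D_x^2\Phi$ exists at each point of $\Gamma_0$. The pair $(\Omega,u_0)$ is called **nondegenerate** if $\Phi_t\det H\ne0$ on $\Gamma_0$.

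**Theorem 5.** *The nondegenerate pairs form an open and dense set. For such a pair, $\Gamma=\partial\mathcal L$ is a compact $C^1$ hypersurface (possibly empty), $\Gamma_0$ is finite, and $\Gamma\setminus\Gamma_0$ is $C^\infty$. Near each $(x_0,t_0)\in\Gamma_0$, $\Gamma$ is a graph*
$$t=t_0-\frac{H(x-x_0)\cdot(x-x_0)}{2\Phi_t(x_0,t_0)}+o(|x-x_0|^2).$$

Generically, therefore, the boundary condition is lost on a smooth open subset of $\partial\Omega$ which moves smoothly, apart from finitely many Morse transitions such as births, mergers and extinctions.

**Remark 2.1.** Genericity cannot be dropped from Theorems 4 and 5. The blowup solutions without loss found in [19] satisfy $\max\Phi=0$, so that $\Gamma=\Sigma\ne\emptyset$.

**Remark 2.2.** We leave three questions open: the optimal exponent for $p\le3$, the density in Theorem 5 for a fixed domain, and whether an exceptional solution can have infinitely many losses.

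**Remark 2.3.** The proofs rest on a change of unknown which removes the boundary condition altogether. It uses the one-dimensional steady states, whose modulations appear as barriers in [13] and as profiles in [15]. We also use the compactness iteration of [4] and the hodograph transform of [11]. Taking quotients of solutions to gain a derivative is the idea of the higher order boundary Harnack principle [7]; see [2] for related Schauder estimates. The use of monotone families follows the generic theory of the obstacle problem [8], and the Sard argument in Section 7 is close to [17]. For genericity by perturbation of the domain, see [10].

Rates and profiles at the first blowup time for $n\ge2$ are studied in [1, 9, 18]. For the leading boundary term in the stationary state constraint problem, see [12, 16].

## 3. Preliminaries

We write $\delta=\operatorname{dist}(\cdot,\partial\Omega)$ and
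$$\mathcal Pv=v_t-\Delta v-|\nabla v|^p,\qquad L=\partial_t-\Delta-p|\nabla u|^{p-2}\nabla u\cdot\nabla .$$
The notation $f\simeq g$ means that $f/g$ lies between two positive constants. All estimates are made on compact time intervals of $(0,\infty)$, and their constants are uniform over compact families of pairs $(\Omega,u_0)$. By $t_*$ we denote a small time in $(0,T^*)$.

We use two known facts. The first is the Bernstein estimate ([23], [19, (3.7)])
$$|\nabla u|\le C\delta^{-\sigma}.\tag{3.1}$$
The second is the following comparison principle [14, Proposition 2.2].

**(C)** Let $\omega\subset\Omega$ be open. Let $v\ge0$ be continuous on $\overline\omega\times[t_1,t_2]$ and satisfy $\mathcal Pv\ge0$ classically inside. If $v\ge u$ at $t=t_1$ and on $(\Omega\cap\partial\omega)\times(t_1,t_2)$, then $v\ge u$.

**Lemma 3.1.** *If $\tau$ is a smooth vector field on $\overline\Omega$, tangent to $\partial\Omega$, then $|u_t|+|\tau\cdot\nabla u|\le C$.*

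*Proof.* Fix a smooth $\alpha:[0,\infty)\to[2,p]$, equal to $p$ on $[0,1]$ and to $2$ on $[2,\infty)$. Let $G_j(\xi)=g_j(|\xi|)$, where $g_j(s)=s^p$ for $s\le j$ and $sg_j'=\alpha(s/j)g_j$. Then $G_j\in C^2$ has quadratic growth, and
$$\min(|\xi|^p,j^{p-2}|\xi|^2)\le G_j\le|\xi|^p,\qquad 2G_j\le\xi\cdot DG_j=|\xi||DG_j|\le pG_j.$$
Let $u_j$ be the global classical solution of (1.1) with nonlinearity $G_j$. It lies between $u$ and the approximations of [19, Section 3], so $u_j\to u$ in $\Omega\times(0,\infty)$. For large $j$ we have $u_j=u$ on $[0,t_*]$. Below, $G=G_j(\nabla u_j)$ and $L_j=\partial_t-\Delta-DG_j(\nabla u_j)\cdot\nabla$. Note that $|\nabla u_j|^2\le1+G$ and $L_ju_j\le-G$.

Choose tangent fields $\tau_1=\tau,\dots,\tau_k$ which span at least a hyperplane at each point of $\overline\Omega$, and put
$$\mathbf v=(1,\ \partial_tu_j,\ \tau_1\cdot\nabla u_j,\dots,\tau_k\cdot\nabla u_j).$$
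A symmetric matrix is determined by its trace and its action on a hyperplane. So the equation gives $|D^2u_j|\le C(|\nabla\mathbf v|+|\mathbf v|+G)$. Commuting the $\tau_i$ with the equation, we get the same bound for $|L_j\mathbf v|$.

Set $z=|\mathbf v|$ and $E^2=|\nabla\mathbf v|^2-|\nabla z|^2$. Then
$$L_jz=z^{-1}\big(\mathbf v\cdot L_j\mathbf v-E^2\big)\le C(|\nabla z|+E+z+G)-E^2/z\le C_1(|\nabla z|+z+G).$$
Hence $Z=z+(C_1+1)u_j\ge1$ satisfies $L_jZ\le C(|\nabla Z|+Z)$. Since $Z=1$ on $\partial\Omega$, the maximum principle bounds $Z$ for $t\ge t_*$, independently of $j$. ∎

We next introduce the change of unknown. Let
$$U(y)=\frac{((p-1)y)^\beta}{p-2},\qquad U'(y)=((p-1)y)^{-\sigma},\qquad a(\varphi)=U^{-1}(\varphi_-).$$
The functions $y\mapsto\varphi+U(y+a(\varphi))$ are one-dimensional steady states. For $\varphi<0$ they are regular and vanish at $0$. For $\varphi\ge0$ they are singular, with boundary value $\varphi$. We smooth this family near $\varphi=0$. Fix a smooth $\chi$ with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and set
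$$V(y,\varphi)=\varphi+U\big(y+a(\varphi)\chi(-\varphi/y)\big),\qquad\psi=V_\varphi,\qquad r=y+a(\varphi).$$

From now on, $y$ also denotes a smooth function on $\overline\Omega$, positive in $\Omega$, with small maximum, and equal to $\delta-\frac12\delta^2\Delta\delta$ near $\partial\Omega$. This choice gives
$$e:=|\nabla y|^2=1+O(y),\qquad\Delta y=O(y).\tag{3.2}$$
Near $\partial\Omega$ we use the orthogonal coordinates $(x,y)$, where $x\in\partial\Omega$ is constant along the gradient lines of $y$. We read $x$ in a chart.

As a first consequence of Lemma 3.1, we have
$$\limsup_{y\to0}\frac{u(x_0,y,t_0)-u(x_0,0,t_0)}{U(y)}\le1\qquad\text{for all }(x_0,t_0)\in M.\tag{3.3}$$
Indeed, by (3.1) and interior estimates, the functions $\rho^{-\beta}\big(u(x_0+\rho x,\rho y,t_0+\rho^2t)-u(x_0,0,t_0)\big)$ are precompact as $\rho\to0$. By Lemma 3.1, any limit is a function $v(y)$, with $v(0)=0$ and $v''+|v'|^p=0$ on $(0,\infty)$. Where $v'>0$ we have $((v')^{1-p})'=p-1$. This forces $v'\le U'$, hence $v\le U$.

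For a function $f(x,y,\varphi,\xi)$, $\xi\in\mathbb R^n$, we write $f=O_*(g)$ if $f$ and all its iterated derivatives with respect to $y\partial_y$, $y\partial_\varphi$, $\partial_x$, $\partial_\xi$ are $O(g)$. When the domain depends smoothly on parameters, these are treated like $x$.

**Lemma 3.2.** *(i) For small $y>0$, $V(y,\cdot)$ is an increasing diffeomorphism of $\mathbb R$ onto $(0,\infty)$, and*
$$\psi\simeq y/r,\qquad V_y\simeq r^{-\sigma},\qquad\psi=O_*(\psi),\qquad V_y=O_*(V_y).$$

*(ii) Let $R>0$. For $y\le y_R$ and any function $\zeta\in C^{2,1}$ with $|\zeta|+|\nabla\zeta|\le R$,*
$$\mathcal P\big(V(y,\zeta)\big)=\psi(y,\zeta)\Big[\zeta_t-\Delta\zeta-\frac{b(y,\zeta)}y\,\zeta_y-N(x,y,\zeta,\nabla\zeta)\Big],\tag{3.4}$$
*where $b\ge1+\sigma/2$, $b=O_*(1)$, $b_\varphi=O_*(y^{\gamma-1})$ and $N=O_*(y^{\gamma-1})$.*

*(iii) For $\varphi\ge-y$ we have $b=1+\sigma$, while $N$ is independent of $\varphi$ and is $O(y^{-\beta}+y^{-\sigma})$.*

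*Proof.* Define $b=2y\psi_y/\psi+pyV_y^{p-1}$. We first prove (i), the assertions on $b$, and
$$\psi_\varphi/\psi=O_*(y^{\gamma-1}),\qquad(V_{yy}+V_y^p)/\psi=O_*(y^{\gamma-1}).\tag{3.5}$$

For $\varphi\ge-2y$ we have $V=\varphi+U(y)+O_*(y^{1+\kappa})$, because $1/\beta-\sigma=1+\kappa$. The remainder vanishes for $\varphi\ge-y$. Thus $\psi=1+O_*(y^\kappa)$ and $b=1+\sigma+O_*(y^\kappa)$, and the claims follow in this range.

For $\varphi\le-2y$ we have $V=U(y+a)-U(a)$, which is an exact steady state and tends to $0$ as $\varphi\to-\infty$. With $s=y/a$, we compute
$$\psi=1-(1+s)^{-\sigma},\qquad g:=\frac{y\psi_y}\psi=\frac{\sigma s}{(1+s)((1+s)^\sigma-1)},$$
$$\frac{\psi_\varphi}\psi=\frac g{\beta|\varphi|},\qquad b=1+\sigma+2g-\frac{1+\sigma}{1+s}.$$
Since $(1+s)^\sigma-1\le\sigma s$, we have $g\ge(1+s)^{-1}$ and $b\ge1+\sigma$. Also $g\simeq(1+s)^{-\sigma}$.

The operators $y\partial_y$ and $\varphi\partial_\varphi$ multiply $s$ and $a$ by constants, and $y\le|\varphi|$. Hence each of the functions $f=\psi,\ V_y,\ g,\ 1+s$ is $O_*(f)$. It follows that $b_\varphi$ and $\psi_\varphi/\psi$ are $O_*\big((a/r)^\sigma|\varphi|^{-1}\big)$. If $a\ge y$, this quantity is at most $Cy^{-\beta}$. If $a\le y$, it is at most $Cy^{-\sigma}|\varphi|^{\sigma/\beta-1}$ with $2y\le|\varphi|\le U(y)$, hence at most $C(y^{\kappa-1}+y^{-\beta})$. Both bounds are $O(y^{\gamma-1})$, which proves the claims.

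Now $\nabla(V(y,\zeta))=V_y(\nabla y+\epsilon\nabla\zeta)$ with $\epsilon=\psi/V_y=O_*(y^\sigma)$. Write
$$|\nabla y+\epsilon\nabla\zeta|^p=e^{p/2}+pe^{p/2}\epsilon\,\zeta_y+\epsilon^2J(x,y,\epsilon,\nabla\zeta),$$
where $J$ is smooth for small $\epsilon$. Direct computation gives (3.4), with
$$\begin{aligned}N={}&\frac{\psi_\varphi}\psi|\nabla\zeta|^2+e\,\frac{V_{yy}+V_y^p}\psi+\psi V_y^{p-2}J\\&+\Big[2(e-1)\frac{\psi_y}\psi+p(e^{p/2}-1)V_y^{p-1}\Big]\zeta_y+\frac{(e^{p/2}-e)V_y^p+V_y\Delta y}\psi.\end{aligned}$$
The first two terms are covered by (3.5). By (i) and (3.2), the other three are $O_*(y^{-\beta})$, $O_*(1)$ and $O_*(y^{-\sigma})$. This proves (ii) and (iii). ∎

We finally need estimates for linear equations with a drift like that in (3.4). Let $Q_\rho=\{|x|<\rho,\ 0<y<\rho,\ |t|<\rho^2\}$, where $y$ is the $n$-th space variable. Let $\mathcal S^k$ be the class of smooth functions with $|D^j\partial_t^lf|\le C_{jl}\,y^{k-j-2l}$ for all $j,l$, and set
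$$\mathcal E=\{z;\ \ z,\nabla z\in\mathcal S^0,\ \ z_t,\ D^2z,\ z_y/y\in\mathcal S^{\gamma-1}\}.$$
If $z\in\mathcal E$, then $\nabla z\in C^{\gamma,\gamma/2}$ and $z$ is $\frac{1+\gamma}2$-Hölder in $t$, up to $y=0$. To see this, join two points at parabolic distance $d$ by a path at height at least $d$.

An operator
$$\mathcal Az=z_t-A^{ij}z_{ij}-\frac By\,z_y-c\cdot\nabla z-c_0z$$
is called **admissible** if:

- $A\in\mathcal S^0\cap C^{\gamma,\gamma/2}$ is symmetric and uniformly elliptic, with $A^{in}=\delta_{in}$ on $y=0$;
- $B\in\mathcal S^0$, $B\ge1+\sigma/2$ and $|\nabla_xB|+|B_t|\le Cy^{\gamma-1}$;
- $c\in\mathcal S^{\gamma-1}$ and $c_0\in\mathcal S^{\gamma-2}$.

These conditions and their constants are preserved when $Q_\rho$, $\rho\le1$, is dilated to $Q_1$. With $\theta=\gamma/4$ we have, for small $y$,
$$\mathcal A(y^{-\theta})>0,\qquad\mathcal A(-y^\theta)\ge\theta^2y^{\theta-2}.\tag{3.6}$$
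The first inequality shows that, for supersolutions $z$ which are bounded below, **the maximum principle needs no condition on $y=0$**. Indeed $y^\theta z$ cannot attain a negative minimum in a thin strip. The same holds in all of $\Omega$, using $e^{Ct}y^{-\theta}$, if the coefficients are bounded away from $\partial\Omega$.

**Lemma 3.3.** *Let $\mathcal A$ be admissible and let $z$ be a bounded solution of $\mathcal Az=f$ in $Q_1$. Then, in $Q_{1/2}$:*

*(a) $|z|\le C\sup_{Q_1}\big(y^2|z|+y^{2-\gamma}|f|\big)$.*

*(b) If $f\in\mathcal S^{\gamma-2}$, then $\nabla z\in\mathcal S^{\gamma-1}$ and $z_t\in\mathcal S^{\gamma-2}$. In particular $z\in C^{\gamma,\gamma/2}$.*

*(c) If $f,c_0\in\mathcal S^{\gamma-1}$, then $z\in\mathcal E$.*

*The bounds in (b) and (c) depend only on $\sup|z|$ and on the bounds for the data.*

*Proof.* **Step 1.** Let $\omega=1-|x|^2-t^2$, $s=y/(\eta\omega)$ and $W=\omega^{-2}(2-s^\theta)$, with $\eta$ small. In the region $0<y<\eta\omega$, the terms of $\mathcal AW$ in which $\omega$ is differentiated are $O(\omega^{-3}y^{-1})$. By (3.6) and $y\le\eta s$,
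$$\mathcal AW\ge\omega^{-2}y^{-2}\big(\theta^2s^\theta-C\eta s-Cy^\gamma\big)\ge y^{\gamma-2}.$$
On $s=1$ we have $W=\eta^2y^{-2}$. The maximum principle gives (a) in this region. In the rest of $Q_{1/2}$, $y$ is bounded below.

**Step 2.** Consider the model case in which $A$ is constant, $B=B(y)$ and $c=c_0=f=0$. Difference quotients of $z$ in $x$ or $t$ are bounded solutions. By interior estimates they are $O(y^{-2}\sup|z|)$, uniformly in the step, so (a) bounds them uniformly. Repeating this, we bound every derivative of $z$ in $(x,t)$ by $C\sup|z|$ in smaller cylinders.

Put $T=\partial_t-\sum_{i,j<n}A^{ij}\partial_{ij}$ and $m(y)=\exp\int_1^yB(s)s^{-1}ds$. Then $(mz_y)_y=mTz$. The limit of $mz_y$ at $y=0$ vanishes, since $z$ is bounded and $1/m$ is not integrable. As $m$ is increasing,
$$|z_y(x,y,t)|\le\int_0^y|Tz(x,s,t)|\,ds.\tag{3.7}$$
So for $k=0,1$ there is a polynomial $\ell(x)$ of degree at most $k$ with $|z-\ell|\le C\rho^{k+1}\sup|z|$ in $Q_\rho$.

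**Step 3.** We prove (b) with $k=0$ and (c) with $k=1$. Interior Schauder estimates give $z\in\mathcal S^0$, so we may absorb $c_0z$ into $f$. After a dilation about a boundary point and a normalization, we may assume $|z|\le1$ and
$$\operatorname{osc}A+\sup y^{1-\gamma}\big(|\nabla_xB|+|B_t|+|c|\big)+\sup y^{2-k-\gamma}|f|\le\varepsilon.$$

We claim that, for suitable small $\rho$ and $\varepsilon$, there is a polynomial $\ell(x)$ of degree at most $k$, with bounded coefficients, such that $|z-\ell|\le\rho^{k+\gamma}$ in $Q_\rho$. Along any sequence with $\varepsilon\to0$, a subsequence of the $z$ converges, locally uniformly in $y>0$, to a solution $z_\infty$ of a model equation. Then $y^2(z-z_\infty)\to0$ uniformly in $Q_{1/2}$. Let $\ell$ be the polynomial of Step 2 for $z_\infty$. Applying (a) to $z-\ell$ in $Q_{2\rho}$, we get
$$\limsup\ \sup_{Q_\rho}|z-\ell|\le C\sup_{Q_{2\rho}}|z_\infty-\ell|\le C\rho^{k+1},$$
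with $C$ independent of $\rho$. The claim follows by fixing $\rho$ with $C\rho^{1-\gamma}<1$.

Now iterate. Subtracting $\ell$ only adds $c\cdot\nabla\ell$ to $f$. When $k=1$, the gradients of the successive polynomials stay bounded, because their increments are $O(\rho^{j\gamma})$. We obtain, at each boundary point, a polynomial $\ell(x)$ with $|z-\ell|\le Cs^{k+\gamma}$ in the cylinder of radius $s$, for all small $s$. Interior Schauder estimates for $z-\ell$, on cylinders of size comparable to $y$, give (b) and (c). ∎

## 4. Proof of Theorem 1.

Define $w$ in $\Omega\times(0,\infty)$ by
$$u=V(y,w).$$
We have $w\le u$. Also $u\ge e^{t\Delta}u_0\ge cy$, while
$$V(y,\varphi)\le y\,U'(a(\varphi))\qquad\text{for }\varphi\le-2y.\tag{4.1}$$
Hence $w$ is bounded. The main task is to show that it is Lipschitz. We write $P=(x,t)$, and $\psi$, $r$ are evaluated at $\varphi=w$ unless stated otherwise.

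**Step 1. Barriers.** Let $\mathcal D$ be a cylinder of fixed size in $M$, centered at $P_0$. We claim that for each $R$ there are $C,\rho_0$ with the following property. If $\rho\le\rho_0$, $|\varphi_0|\le R$ and, for one choice of sign, $\pm(w-\varphi_0)\le R|P-P_0|$ for $P\in\mathcal D$, $y=\rho$, then
$$\pm(w-\varphi_0)\le C(\rho+|P-P_0|)\qquad\text{for }P\in\mathcal D,\ 0<y\le\rho.\tag{4.2}$$

Take
$$\zeta^\pm=\varphi_0\pm\big[K(\rho^2+|P-P_0|^2)^{1/2}+K'(\rho-y)\big].$$
Fix $K\ge R$ so large that $\pm(\zeta^\pm-w)\ge0$ for $P\in\partial\mathcal D$. The bracket in (3.4), multiplied by $\pm1$, is at least
$$K'/y-CK/\rho-C(K,K')y^{\gamma-1}.$$
This is positive if $K'=CK+1$ and $\rho_0$ is small. Since $V\ge0$, the upper bound follows from (C).

For the lower bound, $v=(1+\varepsilon)V(y,\zeta^-)$ is a subsolution, so $v-u$ attains its maximum on the parabolic boundary. By (3.3), this cannot happen at a point with $y=0$ and $\zeta^->0$. At the other points with $y=0$ we have $v=0\le u$. On the rest of the parabolic boundary, $v-u\le C\varepsilon$. Letting $\varepsilon\to0$ proves (4.2).

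**Step 2. Tangential derivatives.** Let $D$ be $\partial_t$ or $\partial_{x_i}$. We show that $|Du|\le C\psi$, that is, $|Dw|\le C$.

Fix a point $(x_0,y_0,t_0)$ and let $a_0$ be the value of $a(w)$ there. If $a_0\le y_0$ or $y_0\ge\rho_0$, then $\psi\ge c$ and Lemma 3.1 suffices. Otherwise, let $\rho$ be the largest number in $[y_0,\rho_0]$ with $w(x_0,\rho,t_0)\le-U(\rho)$.

We have $\psi(\rho,\varphi)\ge c$ for all $\varphi\ge-U(\rho)$. So Lemma 3.1 gives $w\le-U(\rho)+R|P-P_0|$ on $y=\rho$, with $R$ independent of $\rho$ and $\rho_0$. If $\rho_0$ is small, (4.2) yields $w\le-U(\rho)/2$ for $|P-P_0|\le\rho$, $y\le\rho$. By (4.1), $u\le C\rho^{-\sigma}y$ there.

By (3.1), $u$ solves a linear equation with drift $O(1/y)$. Interior estimates at scale $y$ therefore give $|\nabla u|\le C\rho^{-\sigma}$ in the cylinder $Q_{\rho/4}$ centered at $P_0$. By boundary regularity at scale $\rho$, $u$ is classical up to $y=0$ in $Q_{\rho/8}$, with $|D^2u|\le C\rho^{-1-\sigma}$. There $Du$ is bounded and vanishes on $y=0$. Moreover $|L(Du)|\le C\rho^{-2}$, and the drift of $L$ is $O(1/\rho)$. The boundary Lipschitz estimate, together with Lemma 3.1 when $y_0\simeq\rho$, gives
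$$|Du(x_0,y_0,t_0)|\le Cy_0/\rho.$$

Since $\psi\simeq y_0/a_0$, it remains to check that $a_0\le C\rho$. This is clear if $\rho=\rho_0$. Otherwise $w(x_0,\rho,t_0)=-U(\rho)$, and Lemma 3.1 gives $u\ge c\rho^\beta$ for $y=\rho$, $|P-P_0|\le\rho$. As $u$ is a nonnegative supersolution of the heat equation, the rescaled Hopf lemma yields $u(x_0,y_0,t_0)\ge c\rho^{-\sigma}y_0$. Comparing with (4.1), we get $a_0\le C\rho$.

**Step 3. The normal derivative.** By Step 2, (4.2) now applies with both signs and $\varphi_0=w(x_0,\rho,t_0)$. So $w$ has oscillation $O(y_0)$ in the parabolic cylinder of radius $y_0/2$ centered at any point $(x_0,y_0,t_0)$.

Let $\varphi_0$ and $\psi_0$ be the values of $w$ and $\psi$ at the center, and put $v=u-V(y,\varphi_0)$. By Lemma 3.2, $|v|\le C\psi_0y_0$ in this cylinder. Also $v$ solves a linear equation with drift $O(1/y_0)$ and right-hand side $O(\psi_0y_0^{\gamma-1})$. Hence $|\nabla v|\le C\psi_0$ at the center, where $\nabla v=\psi_0\nabla w$. Thus $|\nabla w|\le C$.

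**Step 4. Conclusion.** By Lemma 3.2, near the boundary $w$ solves
$$w_t-\Delta w-\frac{b(y,w)}y\,w_y=N(x,y,w,\nabla w).\tag{4.3}$$
On the cylinders of Step 3, dilated to unit size, $(w-\varphi_0)/y_0$ has bounded gradient and solves a semilinear equation with uniformly smooth nonlinearity. So $w,\nabla w\in\mathcal S^0$ and $w_t\in\mathcal S^{-1}$. The left side of (4.3) is then an admissible operator applied to $w$, and the right side lies in $\mathcal S^{\gamma-1}$. Lemma 3.3(c) gives
$$w\in\mathcal E.\tag{4.4}$$

The linearization of (4.3) at $w$ is
$$\mathcal Az=\psi^{-1}L(\psi z)=z_t-\Delta z-\frac by\,z_y-N_\xi\cdot\nabla z-\Big(\frac{b_\varphi w_y}y+N_\varphi\Big)z.\tag{4.5}$$
It is admissible, and $\mathcal Aw_t=0$. Since $w_t$ is bounded, Lemma 3.3(b) gives $w_t\in C^{\gamma,\gamma/2}$.

So $\Phi:=w|_{y=0}$ has the stated regularity, and $u=\Phi_+$ on $M$. Near a point where $\Phi<0$ we have $u\le Cy$, and $u$ is classical as in Step 2.

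The point $x+s\nu$ has coordinates $(x,s)+O(s^2)$. By (4.4), at this point $w=\Phi(x,t)+O(s^{1+\gamma})$ and $\nu\cdot\nabla w=O(s^\gamma)$. Since $|V_{y\varphi}|\le C/y$ and $|V_{yy}|\le Cy^{-1-\sigma}$, we obtain
$$\nu\cdot\nabla u=V_y(s,\Phi)+O(s^\gamma)=U'(s+a(\Phi))+O(s^\gamma).$$
This is (2.1). Letting $s\to0$ identifies $\Phi$ with the function in the statement. ∎

We record one consequence. Place the origin at a point of $\Gamma$, in a chart which is isometric at $0$. Then $a(w)=O(\rho^{1/\beta})=o(\rho)$ in $Q_\rho$. Hence, after the dilation $(x,y,t)\mapsto(\rho x,\rho y,\rho^2t)$ and as $\rho\to0$,
$$\psi\to1,\qquad\rho^\sigma\nabla u\to U'(y)e_n,\qquad\rho^2L\to L_0:=\partial_t-\Delta_x-\partial_{yy}-\frac{1+\sigma}y\,\partial_y,\tag{4.6}$$
locally uniformly in $y>0$.

## 5. Proof of Theorem 2.

We start with (ii). Assume $\Phi=0$ and $\Phi_{x_1}>0$ at the origin, and write $x=(x_1,x'')$. Define $h(\varphi,x'',y,t)$ near the origin by
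$$w(h,x'',y,t)=\varphi.$$
This change of variables preserves the classes $\mathcal S^k$. So $h\in\mathcal E$ by (4.4), and $h_t$ is bounded. Differentiating the identity $h(w,x'',y,t)=x_1$, we transform (4.3) into
$$h_t-A^{ij}(h,x'',y,\nabla h)\,h_{ij}-\frac{b(y,\varphi)}y\,h_y=\widetilde N(\varphi,x'',y,h,\nabla h).\tag{5.1}$$

Here $A$ is the Gram matrix of the Euclidean gradients of the new coordinates $(w,x'',y)$. It is a smooth, uniformly elliptic function of its arguments. Along the solution $A^{in}=\delta_{in}$ on $y=0$, because $w_y=0$ there. The function $\widetilde N$ is $-h_\varphi N$ plus a smooth term. So it is $O(y^{\gamma-1})$, together with all its derivatives with respect to $y\partial_y$, $y\partial_\varphi$, $x''$, $h$ and $\nabla h$. The gain is that the singular dependence on $\varphi$ now involves only an independent variable.

Let $\partial$ denote derivatives in $(x'',t)$. We prove by induction on $k$ that $\partial^lh\in\mathcal E$ locally for $|l|\le k$. The case $k=0$ is known.

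Differentiating (5.1) gives $\widetilde{\mathcal A}\,\partial^lh=f_l$, where $\widetilde{\mathcal A}$ is the linearization at $h$. This operator is admissible, and both its lower order coefficients lie in $\mathcal S^{\gamma-1}$. The function $f_l$ involves only the $\partial^jh$ with $|j|<|l|$. Each of its terms has exactly one factor which is a derivative of $\widetilde N$ or an entry of $D^2\partial^jh$. The other factors are smooth functions of $x''$, $y$, $\partial^jh$ and $\nabla\partial^jh$.

The induction hypothesis therefore gives $f_l\in\mathcal S^{\gamma-1}$ for $|l|\le k+1$. By Lemma 3.3(c), it suffices to show that $\partial^lh$ is bounded for $|l|=k+1$. For $k=0$ we know this. For $k\ge1$, let $z$ be a difference quotient in $x''$ or $t$ of some $\partial^jh$ with $|j|=k$. It is a bounded function. Since $b(y,\varphi)$ does not depend on $(x'',t)$, the induction hypothesis gives $|z|+|\widetilde{\mathcal A}z|\le Cy^{\gamma-1}$, uniformly in the step. Lemma 3.3(a) bounds $z$ uniformly, which completes the induction.

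It follows that $h(0,x'',0,t)$ is $C^\infty$. Its graph is $\Gamma$, so (ii) is proved.

Near a point where $\Phi>0$, Lemma 3.2(iii) shows that (4.3) already has the form (5.1), with constant $b$ and smooth dependence on all of $x$. The same induction applies to $w$, with $\partial$ ranging over all derivatives in $(x,t)$. Near a point where $\Phi<0$, $u$ is classical and $\nabla u\ne0$, so $u$ is smooth up to the boundary by Schauder theory. This proves (i). ∎

## 6. Proof of Theorem 3.

For $p>3$ we have $\kappa<\sigma<\beta$. Choose coordinates as in (4.6), with $\nabla_x\Phi(0)=ke_1$, $k>0$. Assume that the conclusion fails. Since $\Phi$ is Lipschitz in $t$, for fixed $(x,t)$ with $x_1>0$ we then have
$$\Phi(\rho x,\rho^2t)=k\rho x_1+o(\rho^{1+\kappa}).\tag{6.1}$$

By (4.4), the functions $\rho^{-1-\kappa}(w-kx_1)(\rho x,\rho y,\rho^2t)$ converge along a sequence, locally uniformly in $y\ge0$, to a continuous function $W$. By (6.1), $W=0$ on $\{y=0,\ x_1>0\}$. From $u=V(y,w)$ we get, locally uniformly in $y>0$,
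$$\rho^{-1-\kappa}\big(u-U(y)-kx_1\big)(\rho x,\rho y,\rho^2t)\ \to\ Z:=W+U'(y)\,a(kx_1)\,\chi(-kx_1/y).$$
Since $\mathcal P$ is invariant under addition of constants, Lemma 3.2(iii) gives $\mathcal P(U(y)+kx_1)=O(y^{-\beta})=o(y^{\kappa-1})$. Subtracting this from $\mathcal Pu=0$ and using (4.6), we find $L_0Z=0$ in $y>0$.

In $\{x_1>0\}$, $Z=W$ is a locally bounded solution of a model equation, with zero trace. Work in a cylinder centered on $\{y=0,\ x_1>0\}$, and let $T=\partial_t-\Delta_x$. By Step 2 of Lemma 3.3 and scaling, $\sup|TZ|\le Cs^{-2}\sup|Z|$ when the radius is reduced by $s$. Applying this $j$ times with $s\simeq1/j$ gives $|T^jZ|\le C(Cj^2)^j$ in the cylinder of half radius.

By (3.7), each $T^jZ$ has a uniform limit as $y\to0$. This limit is zero, because the trace of $Z$ is zero. Iterating (3.7), we get
$$|Z|\le C(Cj^2)^j\,\frac{y^{2j}}{(2j)!}.$$
For small $y$ the right side tends to $0$ as $j\to\infty$. So $Z$ vanishes on an open set. Solutions of $L_0Z=0$ are analytic in the space variables for $y>0$, hence $Z(\cdot,\cdot,t)\equiv0$ for some $t$. This is impossible, since $Z\to\infty$ as $y\to0$ when $x_1<0$. ∎

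## 7. Proof of Theorem 4.

We first study the dependence on parameters. In view of Section 8, we also let the domain vary. Given vector fields $\xi_k\in C_c^\infty(\mathbb R^n;\mathbb R^n)$ and small $\mu$, let $\Theta_\mu=\mathrm{id}+\sum_k\mu_k\xi_k$. Consider (1.1) in $\Theta_\mu(\Omega)$ with datum $\lambda u_0\circ\Theta_\mu^{-1}$, and put $\pi=(\lambda,\mu)$. When $\mu$ is present we assume $u_0\in C^2(\overline\Omega)$.

We pull everything back to $\Omega$ by diffeomorphisms $\Psi_\mu$, smooth in $\mu$, with $\Psi_0=\mathrm{id}$. Near the boundary, $\Psi_\mu$ sends the point with coordinates $(x,y)$ to the point with coordinates $(\Theta_\mu x,y)$ in the new domain.

**Lemma 7.1.** *The function $w$ is $C^1$ in $(x,y,t,\pi)$ up to the boundary, and $w_\lambda\simeq1$ locally. The quotients*
$$q^x=\frac{\nabla_xw}{w_\lambda},\qquad q^t=\frac{w_t}{w_\lambda},\qquad q^\mu=\frac{\nabla_\mu w}{w_\lambda}$$
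*are bounded in $\mathcal E$, locally uniformly in $\pi$. They and their space gradients are continuous in all variables.*

*Proof.* For small $t>0$ the solution is classical, and it is a $C^1$ function of $\pi$ with values in $C^1(\overline\Omega)$. At such times $\psi\simeq y$, and $u_\lambda\simeq y$ by the Hopf lemma. So $w(t_*)$ is Lipschitz in $\pi$, uniformly in $\Omega$, and $w_\lambda(t_*)\simeq1$.

The difference $z=w^{\pi'}-w^\pi$ solves $\overline{\mathcal A}z=f$. Here $\overline{\mathcal A}$ is the admissible operator obtained by averaging the coefficients of (4.5) along the segment from $w^\pi$ to $w^{\pi'}$. By (4.4), $f=O(|\mu'-\mu|)$ in $\mathcal S^{\gamma-1}$. Away from the boundary the coefficients are bounded and $f=O(|\mu'-\mu|)$. For large $C$, (3.6) gives in all of $\Omega$
$$\overline{\mathcal A}\big(e^{Ct}(2-y^\theta)\big)\ge cy^{\theta-2},\qquad\overline{\mathcal A}\big(e^{-Ct}(1+y^\theta)\big)\le0.$$
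The first inequality and the maximum principle yield
$$|z|\le C\Big(\sup|z(t_*)|+\sup y^{1-\gamma}|f|\Big)\le C|\pi'-\pi|.\tag{7.1}$$

By Lemma 3.3(b), the difference quotients in $\pi$ are precompact for uniform convergence. Any limit is a bounded solution of the linearized equation, with prescribed value at $t_*$. Such a solution is unique, by the maximum principle. So the derivatives in $\pi$ exist, and the same argument shows that they are continuous. The second barrier gives $w_\lambda\ge c$, and Lemma 3.3(b) gives $\nabla w_\lambda\in\mathcal S^{\gamma-1}$.

Let $D$ be a derivative in $x$, $t$ or $\mu$. Then $\mathcal ADw\in\mathcal S^{\gamma-1}$ by (4.4), while $\mathcal Aw_\lambda=0$. Let $c_0$ be the zero order coefficient in (4.5). The bounded function $q=Dw/w_\lambda$ solves
$$(\mathcal A+c_0)q-2\nabla\log w_\lambda\cdot\nabla q=w_\lambda^{-1}\mathcal ADw.\tag{7.2}$$
This operator is admissible and has no zero order term. So $q\in\mathcal E$ by Lemma 3.3(c). The continuity of $\nabla q$ in $\pi$ follows from the uniform bounds. ∎

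In the rest of this section $\mu$ is absent.

**Proof of (i).** The function $m(t,\lambda)=\max_{\partial\Omega}\Phi(\cdot,t;\lambda)$ is locally Lipschitz, and its slopes in $\lambda$ are locally $\simeq1$. Its zero set is therefore the graph of a locally Lipschitz function $\lambda=\Lambda_*(t)$ over an open set of times.

A Lipschitz function of one variable maps both null sets and the set where its derivative vanishes to null sets. So for almost every $\lambda$, $\Lambda_*$ has a nonzero derivative at each point of $\Lambda_*^{-1}(\lambda)$. For such $\lambda$, $m(\cdot,\lambda)$ changes sign at each zero $T_i$, with $|m|\simeq|t-T_i|$ nearby. Since $m<0$ for small and for large $t$, the number of zeros is finite and even. Assertion (i) now follows from Theorem 1.

**Proof of (ii).** By Lemma 7.1, $\{\Phi=0\}$ is the graph of a $C^1$ function $\lambda=\Lambda(P)$ over an open subset of $M$. Its level sets are the free boundaries, and its critical points form the sets $\Sigma$. The coarea formula gives $\mathcal H^{n-1}(\Gamma)<\infty$ for almost every $\lambda$.

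To estimate $\Sigma$ we use the convexity of $|\xi|^p$. For small $t>0$, the classical solution is a $C^2$ function of $(t,\lambda)$ with values in $C^1(\overline\Omega)$, since the nonlinearity is $C^2$. Its second derivatives in $(t,\lambda)$ are thus $O(\delta)$, while $u_\lambda\ge c\delta$. Hence, for large $K$, the map
$$(h,k)\mapsto u^{h,k}:=u\big(\cdot,t+h;\ \lambda+k+K(h^2+k^2)\big)$$
is convex near $(0,0)$ when $t=t_*$. Convex combinations of solutions are supersolutions. So by (C) the convexity persists for $t\ge t_*$, and
$$u^{h,k}\ge u+u_\lambda(hq^t+k).$$

Fix $(x,t)\in M$ and take $k=|h|\,|q^t(x,0,t)|+h^2$. Then $u^{h,k}\ge u$ at $(x,y,t)$ for all small $y$. The corresponding signed traces are ordered in the same way. As $\Phi$ is Lipschitz in $\lambda$, this gives
$$\Phi(x,t+h)\ge\Phi(x,t)-C\big(|h|\,|q^t(x,0,t)|+h^2\big).\tag{7.3}$$

Let $P_0=(x_0,t_0)\in\Sigma$. The functions $q^x$ and $q^t$ vanish at $P_0$ and are Lipschitz in $x$. So $|\Phi(x,t_0)|\le C|x-x_0|^2$ and $|q^t(x,0,t_0)|\le C|x-x_0|$. With (7.3) we obtain $\Phi(P)\ge-C|P-P_0|^2$, that is,
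$$\Lambda(P)\le\Lambda(P_0)+C|P-P_0|^2.$$

Let $\mathcal C$ be a small compact piece of the critical set of $\Lambda$. By symmetry, $|\Lambda(P)-\Lambda(P')|\le C|P-P'|^2$ on $\mathcal C$. At a Lebesgue density point $P$ of $\mathcal C$, this improves to $o(|P-P'|^2)$. Indeed, for any $j$, each $P'\in\mathcal C$ close enough to $P$ can be reached from $P$ by $j$ jumps within $\mathcal C$, each of length at most $3|P-P'|/j$.

Let $\varepsilon>0$. By Vitali's lemma, cover the density points by balls of radii $\rho_i<\varepsilon$, with $\sum\rho_i^n\le C$, on which $\Lambda|_{\mathcal C}$ oscillates by at most $\varepsilon\rho_i^2$. Cover the remaining null set by balls with $\rho_i<\varepsilon$ and $\sum\rho_i^n\le\varepsilon$. Consider the sum of $\rho_i^{n-2}$ over the balls which meet $\mathcal C\cap\{\Lambda=\lambda\}$. Its integral in $\lambda$ is at most $C\varepsilon$. By Fatou's lemma, $\mathcal H^{n-2}(\mathcal C\cap\{\Lambda=\lambda\})=0$ for almost every $\lambda$. Countably many such pieces cover the critical set.

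For $n=2$ this means $\Sigma=\emptyset$, so $\Gamma$ is a compact one-dimensional $C^1$ manifold. ∎

## 8. Proof of Theorem 5.

**Step 1. Expansion on $\Gamma_0$.** We have $\nabla_x\Phi=\Phi_\lambda q^x$, where $\Phi_\lambda$ is continuous and $q^x\in\mathcal E$. Place the origin at a point of $\Gamma_0$. Then $q^x(0)=0$, so the Hessian exists there and equals $H=\Phi_\lambda\nabla_xq^x$. Moreover, locally uniformly in $(x,t)$,
$$\rho^{-1}\nabla_x\Phi(\rho x,\rho^2t)\to Hx,\qquad\rho^{-2}\Phi(\rho x,\rho^2t)\to\tfrac12Hx\cdot x+\Phi_t(0)\,t.\tag{8.1}$$

If $\Phi_t\det H\ne0$, the two limits have no common zero except the origin, so the point is isolated in $\Gamma_0$. For a nondegenerate pair, the compact set $\Gamma_0$ is thus finite. The other stated properties follow from the implicit function theorem, (8.1) and Theorem 2.

**Step 2. Openness.** Let $(\Omega_i,u_{0,i})\to(\Omega,u_0)$. The first inequality in (7.1) applies equally to $w_i-w$. So $w_i\to w$ uniformly on compact time intervals.

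The sets $\Gamma_i$ stay in a fixed compact time interval. For small times this follows from the local theory. For large times, let $-\Delta\phi_i=1$ in $\Omega_i$, with zero boundary values. For a small fixed $c$, the functions $c\phi_i$ are supersolutions. Since $u$ decays in $C^1$ and $w_i\to w$, there is a time $T$ with $u_i(T)\le c\phi_i$ for all large $i$. By (C) and (2.1), $\Phi_i<0$ for $t\ge T$.

By the uniform estimates, $\Phi_i\to\Phi$ in $C^1_{loc}$. Along a subsequence, $\partial_\lambda\Phi_i$ converges uniformly to a positive function, and $q_i^x$ converges uniformly together with $\nabla_xq_i^x$. Hence any limit of points where $\Phi_i$, $\nabla_x\Phi_i$ and $\partial_t\Phi_i\det H_i$ vanish is a point of $\Gamma_0$ with $\Phi_t\det H=0$. This proves openness.

For the density we may assume $u_0\in C^2(\overline\Omega)$, after replacing $u_0$ by $u(\cdot,t_*)$. The key point is that deformations of the domain can tilt $\Phi$ in every direction.

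**Step 3. Tilting.** *Let $P_0\in\Gamma$ and let $\mathbf e$ be a unit tangent vector to $\partial\Omega$ at $P_0$. There is a field $\xi$ such that, for $\Theta_\mu=\mathrm{id}+\mu\xi$, we have $\mathbf e\cdot\nabla_xq^\mu(P_0)\ne0$ at $\pi=(1,0)$.*

We use fields with $|\xi|\le1$ and $\xi=-\eta\nu$ on $\partial\Omega$, where $0\le\eta\le1$. Extend $\eta$ to $\overline\Omega$ with the same bounds, independently of $y$ near the boundary. Let $v$ be the derivative of the solution with respect to $\mu$ at fixed points of $\mathbb R^n$. Then $Lv=0$, and
$$v=\psi w_\mu-\partial_\mu\Psi_\mu\cdot\nabla u=\eta V_y+\psi\vartheta,$$
where $\vartheta$ is bounded and lies in $\mathcal S^0$ near the boundary. Here we used $yV_y/\psi=O_*(1)$. The bounds for $\vartheta$ depend on $\xi$.

Add a large multiple of $u_\lambda=\psi w_\lambda$ to the function $v$ corresponding to $\eta\equiv1$. This gives a fixed solution $v_*=V_y+\psi\vartheta_*$ of $Lv_*=0$ with $\vartheta_*\ge0$. It satisfies $v_*\simeq r^{-\sigma}$ and $|\nabla_xv_*|\le C\psi/y$.

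For general $\xi$, we have $v=-\xi\cdot\nabla u$ on the parabolic boundary of $\Omega\times(0,t_*)$. So $|v|\le C_1v_*$ at $t=t_*$, with $C_1\ge1$ independent of $\xi$. The functions $(C_1v_*\pm v)/\psi$ are bounded below and are annihilated by $\mathcal A$. By the maximum principle,
$$|v|\le C_1v_*\le Cr^{-\sigma},\qquad\text{uniformly in }\xi.\tag{8.2}$$

Place the origin at $P_0$, as in (4.6). Take $\eta(x)=\eta_0(x/\rho)$, where $\eta_0\not\equiv0$ is smooth, has values in $[0,1]$, and has compact support in $\{x\cdot\mathbf e>1\}$. The function $z=(v-\eta v_*)/\psi$ is bounded. In $Q_{R\rho}$ we have $r\le C_R\rho$, $|\nabla u|\le Cr^{-\sigma}$ and $|\nabla_xu|\le C\psi$. Hence, by (8.2),
$$|z|\le C_R\frac{\rho^\beta}y,\qquad|\mathcal Az|=\frac{|v_*L\eta-2\nabla\eta\cdot\nabla v_*|}\psi\le C\,\frac{\rho^{-2}r^\beta+\rho^{-1}}y\le C_R\frac{\rho^{\beta-2}}y.$$
After dilation, Lemma 3.3(a) gives
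$$|z|\le C_R\,\rho^{-\sigma}\quad\text{in }Q_{R\rho/2}.\tag{8.3}$$

By (8.2), (8.3) and (4.6), the functions $\rho^\sigma v(\rho x,\rho y,\rho^2t)$ converge along a sequence to a solution of $L_0\tilde v=0$ in the half-space, for all $t\in\mathbb R$. Moreover $|\tilde v|\le Cy^{-\sigma}$, and $\tilde v-\eta_0U'(y)$ is locally bounded. So $g=\tilde v/U'(y)$ is bounded, takes the boundary values $\eta_0$ continuously, and solves
$$g_t=\Delta g+\frac\beta y\,g_y.$$

This problem has only one bounded solution. Indeed $y^{\sigma/2}$ is a strict supersolution. The difference of two solutions can thus be compared with $\varepsilon y^{\sigma/2}+\varepsilon'(1+|x|^2+t^2)^{1/2}$ in a strip $0<y<Y_\varepsilon$, and one lets $\varepsilon'\to0$, then $\varepsilon\to0$. Hence $g$ is the stationary solution given by the Poisson formula of [5, Section 2.4], and
$$\tilde v=c\int_{\mathbb R^{n-1}}\frac{\eta_0(x')\,dx'}{(|x-x'|^2+y^2)^{(n-1+\sigma)/2}},\qquad c>0.$$
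By the choice of the support of $\eta_0$, we have $\mathbf e\cdot\nabla_x\tilde v(0)>0$.

In $Q_{\rho/2}$ the coordinates do not depend on $\mu$, for $\mu$ small. There $w_\mu=z$, and $q^\mu=z/w_\lambda$ solves (7.2) with zero right-hand side. By (8.3) and Lemma 3.3(c), the functions $\rho^\sigma q^\mu(\rho x,\rho y,\rho^2t)$ are bounded in $\mathcal E$ on $Q_{1/4}$. They converge to $\tilde v/\Phi_\lambda(0)$, so their gradients at the origin converge as well. The claim follows by taking $\rho$ small.

**Step 4. Density.** By Step 3, Lemma 7.1 and the compactness of $\Gamma$, we can choose finitely many fields $\xi_k$ such that, for $\pi=(1,0)$, the matrix $\nabla_xq^\mu$ has rank $n-1$ everywhere on $\Gamma$. We show that almost every $\pi$ near $(1,0)$ gives a nondegenerate pair.

By Step 2, the free boundary for such $\pi$ lies near $\Gamma$. So it suffices to work in small neighborhoods $\mathcal U$ of a point $P_0\in\Gamma$ and $\Pi$ of $(1,0)$. After relabeling, the matrix $J=\Phi_\lambda\nabla_xq^{\mu'}$ is invertible at the base point, where $\mu'=(\mu_1,\dots,\mu_{n-1})$. Set
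$$E_\rho=\{(P,\pi)\in\mathcal U\times\Pi;\ |\Phi|<\rho^2,\ |\nabla_x\Phi|<\rho\}.$$
We claim that its Lebesgue measure satisfies
$$|E_\rho|\le C\rho^{n+1}.\tag{8.4}$$

Fix $P=(x,t)$. Let $\Lambda(P,\mu)$ solve $\Phi(P;\Lambda,\mu)=0$, and put $F(x',\mu)=\Phi(x',t;\Lambda(P,\mu),\mu)$. Suppose that $(P,\lambda,\mu)\in E_\rho$. Since $\Phi_\lambda\simeq1$ and $q^x$ is Lipschitz in $x$, we have
$$|\lambda-\Lambda(P,\mu)|\le C\rho^2,\qquad|F(x',\mu)|\le C\rho^2\quad\text{for }|x'-x|\le\rho.\tag{8.5}$$
On the other hand $\nabla_\mu\Lambda=-q^\mu(P)$, so that
$$\nabla_{\mu'}F=\Phi_\lambda(x',t)\big(q^{\mu'}(x',0,t)-q^{\mu'}(x,0,t)\big)=(J+o(1))(x'-x),$$
where $o(1)$ is small when $\mathcal U$, $\Pi$ and $\rho$ are small. If $\mu$ and $\bar\mu$ differ only in their first $n-1$ components, it follows that
$$\max_{|x'-x|=\rho}|F(x',\mu)-F(x',\bar\mu)|\ge c\rho\,|\mu-\bar\mu|.$$
So, for fixed $P$ and fixed remaining components of $\mu$, (8.5) confines $\mu'$ to a set of diameter $C\rho$. For each such $\mu$, it confines $\lambda$ to an interval of length $C\rho^2$. Fubini's theorem gives (8.4).

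Let $E_\rho(\pi)\subset\mathcal U$ be the slice of $E_\rho$ at $\pi$. By (8.4) and Fatou's lemma,
$$\liminf_{\rho\to0}\rho^{-n-1}|E_\rho(\pi)|<\infty\qquad\text{for almost every }\pi\in\Pi.$$
Fix such a $\pi$ and a point of its set $\Gamma_0$ in $\mathcal U$. The parabolic dilation has Jacobian $\rho^{n+1}$. By (8.1) and Fatou's lemma, the nonempty open set
$$\big\{(x,t);\ |Hx|<1,\ \big|\tfrac12Hx\cdot x+\Phi_t\,t\big|<1\big\}$$
has finite measure. This set is invariant under translations along $\ker H$, and also under translations in $t$ if $\Phi_t=0$. Therefore $\Phi_t\det H\ne0$, and the theorem follows. ∎
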